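\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,bm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\calh}{\mathcal{H}}
\newcommand{\cala}{\mathcal{A}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\x}{\bm x}
\newcommand{\y}{\bm y}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\red}{\operatorname{red}}

\begin{document}

\title[Computing all versions of Heegaard Floer homology]{An algorithm for computing all versions of Heegaard Floer homology over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a combinatorial algorithm for the minus, plus and infinity versions of Heegaard Floer homology of a closed oriented three-manifold, with integer coefficients, and for the full link Floer complex of a link in any such manifold. More generally, the algorithm determines the signed counts of holomorphic disks in an arbitrary Heegaard diagram, up to a change of basis.
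\end{abstract}


\maketitle

\section{Introduction}

Ozsv\'ath and Szab\'o \cite{OS1,OS2} associate a chain complex $CF^-(Y,\s)$ over $\Z[U]$ to a closed oriented three-manifold $Y$ with a ${\rm Spin}^c$ structure $\s$. Its generators come from a Heegaard diagram. Its differential is a signed count of holomorphic disks, and $U$ records how often a disk crosses a basepoint. The groups $HF^-$, $HF^+$, $HF^\infty$ and $\widehat{HF}$ are all derived from this complex, the last by setting $U=0$. A link in $Y$ gives a complex of the same kind, with two variables for each component \cite{OSknots,Ras,OSlinks}.

Sarkar and Wang \cite{SW} showed that $\widehat{HF}$ and $\widehat{HFK}$ can be computed combinatorially over $\mathbb F_2$. They used \emph{nice} diagrams, in which every region without a basepoint is a bigon or a square, and they asked whether the method extends to $HF^-$ and $HF^+$. The difficulty is that in higher genus the basepoint region has many sides, and the disks that cross it are not understood.

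Several extensions are known. Ozsv\'ath, Stipsicz and Szab\'o treated the disks that cross the basepoints at most once \cite{OSS1}, and constructed a combinatorial lift of the hat version to $\Z$ \cite{OSS3}. Grid diagrams give all versions for links in $S^3$ \cite{MOS,MOST}. The most general result we know of is due to Manolescu, Ozsv\'ath and Thurston \cite{MOT}. Using grid diagrams and the link surgery formula, they compute $HF^+$ and the $U$-adic completions of $HF^-$ and $HF^\infty$ for every three-manifold, with coefficients in $\mathbb F_2$. They leave a sign refinement open.

In this paper we show that nice diagrams determine the whole complex, with its signs, without completion, and for links in any three-manifold.

\begin{thm}\label{thm:homology}
For every closed oriented three-manifold $Y$ and every ${\rm Spin}^c$ structure $\s$, the complex $CF^-(Y,\s)$ over $\Z[U]$ can be computed combinatorially from a Heegaard diagram of $Y$. Hence so can $HF^-$, $HF^+$, $HF^\infty$ and $\widehat{HF}$ with integer coefficients. The same holds with twisted coefficients, and for the link Floer complex over $\Z[U_1,V_1,\ldots,U_\ell,V_\ell]$ of any oriented $\ell$-component link in $Y$.
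\end{thm}

This follows from a statement about the disks themselves.

\begin{thm}\label{thm:counts}
There is an algorithm which takes any pointed Heegaard diagram and an integer $M\geq0$, and assigns an integer to each positive domain of index one whose multiplicities add up to at most $M$. Up to a gauge transformation, these integers are the signed counts of holomorphic disks. The algorithm only performs finger moves, counts empty bigons and squares, and cancels pairs of generators.
\end{thm}

A gauge transformation is a change of basis by positive domains of index zero (Definition \ref{defn:gauge}). The counts depend on the almost complex structure through such transformations, so an ambiguity of this kind cannot be avoided. For a domain which is not a concatenation of two nontrivial positive domains, the algorithm returns the actual count.

We also remove the handleslides from the Sarkar--Wang algorithm, so that our proof uses invariance under isotopy only.

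\begin{thm}\label{thm:nice}
There is an algorithm which makes any pointed Heegaard diagram nice by finger moves alone. The moves can be taken to avoid any given finite set of points in the complement of the curves.
\end{thm}

The idea of the proof is to let the basepoint vary. Suppose there is one basepoint. For any point $q$, we can make the diagram nice for $q$, count the disks missing $q$, and carry the result back by cancellation. The answers for different points are at first in unrelated bases. They fit together when the diagrams refine one another, because in a diagram nice for $q$ no gauge transformation affects the domains missing $q$. This reaches every domain that misses some region. To go further, we observe that if an index one domain crosses the basepoint of a nice diagram $j\geq1$ times, then it crosses some other region fewer than $j$ times. So we can induct on $j$.

Several ingredients have predecessors. Regarding disk counts as a function on positive domains, up to change of basis, is the point of view of the formal complex structures of \cite{MOT}. The cancellation formula for a finger move goes back to Floer \cite{Floer}, and is used for nice isotopies in \cite{OSS2}. Our signs come from the uniqueness theorem of \cite{OSS3}; for grid diagrams, combinatorial and analytic signs were compared in \cite{Sar,Eft}. The finger moves in Theorem \ref{thm:nice} are those of \cite{SW}. Plamenevskaya \cite{Pla} observed that handleslides are not needed for diagrams coming from open books, and our proof creates her situation in an arbitrary diagram.

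The algorithm is not practical: our proof of termination gives only a bound of Ackermann type. We do not treat cobordism maps or four-manifold invariants, which are computed modulo $2$ in \cite{MOT}.

Section \ref{sec:prelim} sets up notation and states what we use from Floer theory. Section \ref{sec:signs} determines the signed counts in nice diagrams. Section \ref{sec:nice} proves Theorem \ref{thm:nice}. Section \ref{sec:algorithm} gives the main algorithm and proves Theorems \ref{thm:counts} and \ref{thm:homology}. Section \ref{sec:examples} contains examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Diagrams and domains}

A \emph{Heegaard diagram} $\calh=(\Sigma,\bm\alpha,\bm\beta)$ consists of a closed connected oriented surface of genus $g$ and two transverse families, each of $N=g+k-1\geq1$ disjoint circles. We require that $\Sigma\setminus\bm\alpha$ have $k$ planar components $A_1,\ldots,A_k$, and that $\Sigma\setminus\bm\beta$ have $k$ planar components $B_1,\ldots,B_k$. The circles are ordered and oriented. A \emph{basepoint system} is a set $Q$ of $k$ points off the curves, with one point in each $A_i$ and one in each $B_j$. A diagram with a basepoint system is \emph{pointed}.

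The \emph{generators} are the intersection points of the tori $T_\alpha=\prod\alpha_i$ and $T_\beta=\prod\beta_i$ in $\Sym^N(\Sigma)$. The \emph{regions} are the components of $\Sigma\setminus(\bm\alpha\cup\bm\beta)$. A \emph{domain} from $\x$ to $\y$ is an integral combination $D$ of regions such that the $\alpha$ part of $\partial D$ has boundary $\y-\x$. The endpoints $\x$ and $\y$ are part of the data. We write $n_p(D)$ for the multiplicity at a point $p$, and $n_X(D)=\sum_{p\in X}n_p(D)$ for a finite set $X$. A domain is \emph{positive} if all its multiplicities are nonnegative, and \emph{trivial} if they all vanish. A nontrivial positive domain is \emph{indecomposable} if it is not a concatenation of two nontrivial positive domains.

The Maslov index is additive under concatenation, and is given by Lipshitz's formula \cite{Lip}
\begin{equation}\label{eq:index}
\mu(D)=e(D)+\mu_{\x}(D)+\mu_{\y}(D).
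\end{equation}
Here $e$ is the Euler measure, which is $1-n/2$ on a $2n$-gon. The term $\mu_{\x}(D)$ is the sum, over the coordinates of $\x$, of the average of the four adjacent multiplicities. Each $A_i$ and each $B_j$ is a domain of index two from any generator to itself.

\subsection{Orientations}\label{sec:orient}

The oriented tangent vectors of the circles give translation invariant framings of $T_\alpha$ and $T_\beta$, and hence Spin structures. We orient moduli spaces by the standard construction from these structures \cite[Chapter 8]{FOOO}; see \cite{AM} for the Heegaard Floer setting. The construction attaches to each generator $\x$ an infinite cyclic group $o(\x)$, which depends only on the two framed subspaces of $T_{\x}\Sym^N(\Sigma)$. It attaches to each rigid strip from $\x$ to $\y$ an isomorphism $o(\x)\to o(\y)$, which depends only on the linearized operator and the framings along the boundary.

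The \emph{formal generator} of $\x$ records which $\beta$ circle meets each $\alpha_i$ in $\x$, and the sign of that intersection. It determines the two framed subspaces up to a contractible choice, so it determines $o(\x)$. We choose a generator of this group once for each formal generator, and use it in all diagrams with $N$ pairs of circles. Rigid strips then have signs.

\subsection{The differential and its models}

Let $\cala(\calh)$ be the ring of formal sums $a=\sum a(D)\,D$ over positive domains, with integer coefficients. Infinite sums are allowed. The product of two domains is their concatenation, read from left to right, and is zero if the endpoints do not match. This is well defined because a positive domain has finitely many decompositions into two positive domains. The unit $1$ is the sum of the trivial domains.

\begin{defn}\label{defn:gauge}
A \textbf{gauge transformation} is an element $f\in\cala(\calh)$ supported on domains of index zero, in which every trivial domain has coefficient $1$.
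\end{defn}

Gauge transformations form a group, with inverses given by geometric series.

Fix a complex structure $\mathfrak j$ on $\Sigma$ and a generic nearly symmetric perturbation $J$ of $\Sym^N(\mathfrak j)$, as in \cite{OS1}. For a domain $D$ of index one, let $c(D)\in\Z$ be the signed number of $J$-holomorphic strips with domain $D$, modulo translation. Put $\partial=\sum c(D)\,D$.

\begin{thm}[\cite{OS1,OSlinks}; \cite{FOOO} for the signs]\label{thm:floer}\
\begin{enumerate}
\item If $c(D)\neq0$ then $D$ is positive. Thus $\partial\in\cala(\calh)$.
\item We have $\partial^2=\omega$, where
$$\omega=\sum_{i}\epsilon(A_i)\,A_i-\sum_j\epsilon(B_j)\,B_j .$$
Here each $A_i$ or $B_j$ is summed over all generators, as a domain from the generator to itself. The integer $\epsilon(A_i)$ is the signed number of holomorphic disks with domain $A_i$ and boundary on $T_\alpha$ passing through a generic point of $T_\alpha$, and similarly for $\epsilon(B_j)$. For $k=1$ we have $\omega=0$.
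\item Changing $\mathfrak j$ and $J$ conjugates $\partial$ by a gauge transformation.
\end{enumerate}
\end{thm}

These facts are usually stated after summing over domains, under an admissibility hypothesis which makes the sums finite. Their proofs treat one homotopy class at a time, and give the form above with no such hypothesis. In (3), the gauge transformation is the continuation map, whose only strips with trivial domain are constant. Sign conventions differ by the factor $(-1)^{{\rm gr}(\x)}$ in $c(D)$, where ${\rm gr}$ is the mod $2$ grading, and this factor reverses the sign of $\partial^2$. We use the convention in which $\epsilon(A_i)=1$ when $A_i$ is a disk.

\begin{defn}
A \textbf{model} of $\calh$ is an element $f^{-1}\partial f$, where $f$ is a gauge transformation.
\end{defn}

The set of models does not depend on $\mathfrak j$ or $J$. Since $\omega$ is central, every model $a$ satisfies $a^2=\omega$. If $D$ is indecomposable of index one, then $a(D)=c(D)$ for every model $a$.

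\section{Signed counts in nice Heegaard diagrams}\label{sec:signs}

\begin{defn}
A diagram is \textbf{nice for} a basepoint system $Q$ if every region disjoint from $Q$ is a bigon or a square. A domain from $\x$ to $\y$ is an \textbf{empty polygon} if it is an embedded bigon or square of multiplicity one, with convex corners at the coordinates where $\x$ and $\y$ differ, and it contains no other coordinate of $\x$ or $\y$.
\end{defn}

\begin{lemma}\label{lem:positive}
A nontrivial positive domain $D$ supported on bigon and square regions has $\mu(D)\geq1$. In particular, if $\mu(D)=1$ then $D$ is indecomposable.
\end{lemma}

\begin{proof}
All three terms in \eqref{eq:index} are nonnegative. Suppose $\mu(D)=0$. Then $D$ vanishes near every coordinate of $\x$ and $\y$. The $\alpha$ part of $\partial D$ has boundary $\y-\x$ and vanishes near these points, so it is a cycle. It vanishes somewhere on each $\alpha_i$, so it is zero. The same holds for the $\beta$ part. Hence $D$ is a multiple of $\Sigma$, and so $D$ is trivial.
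\end{proof}

We use the following result, together with Lipshitz's identification of strips in $\Sym^N(\Sigma)$ with curves in $\Sigma\times[0,1]\times\mathbb R$ \cite{Lip}. Nice diagrams are automatically admissible \cite[Corollary 3.2]{LMW}.

\begin{thm}[{Sarkar--Wang \cite[Section 3]{SW}}]\label{thm:SW}
Let $\calh$ be nice for $Q$, and let $D$ be a positive domain with $\mu(D)=1$ and $n_Q(D)=0$. Take the product complex structure, and perturb the curves generically. If $D$ is an empty polygon, it has a unique holomorphic representative up to translation, and this is cut out transversally. Otherwise it has none.
\end{thm}

\subsection{Signs}

The \emph{formal flow} of an empty polygon is the picture consisting of the polygon, short extensions of its sides, and a small cross at each stationary coordinate. The arcs carry their labels and orientations, and the picture is taken up to orientation preserving diffeomorphism. For each $N$ there are finitely many formal flows. A \emph{sign assignment} \cite[Section 2]{OSS3} is a function $S$ from formal flows to $\{\pm1\}$ with the following properties.
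\begin{itemize}
\item[(S1)] $S(\phi_1)S(\phi_2)=1$ if the concatenation $\phi_1\phi_2$ is a disk or annulus bounded by $\alpha$ circles.
\item[(S2)] $S(\phi_1)S(\phi_2)=-1$ if $\phi_1\phi_2$ is a disk or annulus bounded by $\beta$ circles.
\item[(S3)] $S(\phi_1)S(\phi_2)+S(\phi_3)S(\phi_4)=0$ if $\phi_1\phi_2$ and $\phi_3\phi_4$ are the two decompositions of the domain in one of the planar pictures listed in \cite{OSS3}. These show two disjoint polygons, or two polygons sharing a moving coordinate.
\end{itemize}

\begin{thm}[{Ozsv\'ath--Stipsicz--Szab\'o \cite[Theorem 1.1]{OSS3}}]\label{thm:OSS}
For each $N$ a sign assignment exists. Any two are related by $S'(\phi)=u(\x)S(\phi)u(\y)$ for all flows $\phi$ from $\x$ to $\y$, where $u$ is a function from formal generators to $\{\pm1\}$.
\end{thm}

One can find a sign assignment by solving a finite linear system over $\mathbb F_2$. We fix one, and write $S(D)$ for its value on the formal flow of an empty polygon $D$.

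\begin{prop}\label{prop:signs}
The generators of the groups $o(\x)$ in Section \ref{sec:orient} can be chosen so that $c(D)=S(D)$ for every indecomposable empty polygon $D$, in every diagram with $N$ pairs of circles.
\end{prop}

\begin{proof}
Start with any choice of generators. We first show that $c(D)$ depends only on the formal flow.

For each formal flow $\phi$, close up its arcs outside the polygon to get a diagram $\calh_\phi$ on the sphere in which the polygon is a single region. Let $s(\phi)$ be the count of this region. It does not depend on the complex structure, because a region is indecomposable.

Let $D$ be an indecomposable empty polygon with formal flow $\phi$, in any diagram. Its moduli space can neither break nor bubble, so we may compute $c(D)$ with $\Sym^N(\mathfrak j)$ and generically perturbed curves. There is then a unique representative, and it is regular. It is the Riemann map for a bigon, or the double branched cover for a square, times constants \cite[Section 3]{SW}. It lies in $\Sym^N(V)$, where $V$ is a union of disjoint disks around the polygon and the stationary coordinates. Its boundary lies on the products of the arcs which make up $\phi$. Transplant $V$, with these arcs and its complex structure, into $\calh_\phi$. This preserves the strip, its linearized operator and the framings. Hence $c(D)=s(\phi)=\pm1$.

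Next we show that $s$ is a sign assignment. Each picture in (S1)--(S3) shows a domain $E$ of index two, tiled by bigons and squares. Close up the arcs outside $E$ to get a Heegaard diagram, on the torus if $E$ is an annulus and on the sphere otherwise. The polygons $\phi_i$ are indecomposable by Lemma \ref{lem:positive}, so their counts are $s(\phi_i)$. Now compare the coefficients of $E$ in $\partial^2=\omega$. This gives (S3). It also gives (S1) and (S2), provided that $\epsilon(E)=1$ for disks and for annuli. The number $\epsilon$ is defined in the same way for the two tori, and it is $1$ for disks by our convention. So it remains to see that disks and annuli have the same $\epsilon$.

The number $\epsilon(E)$ is the degree of an evaluation map. It depends only on a neighborhood of $E$, and is unchanged by deforming the complex structure, adding stationary circles, or reversing orientations of circles. So consider the circles $|z_1|=r$ and $|z_2|=1$ in $\mathbb C$, with $0<r<1$. Identify $\Sym^2(\mathbb C)$ with $\mathbb C^2$ by $\{z_1,z_2\}\mapsto(z_1+z_2,\,z_1z_2/r)$. The product of the circles becomes the torus
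$$(\theta_1,\theta_2)\longmapsto\bigl(e^{i\theta_2}+re^{i\theta_1},\ e^{i(\theta_1+\theta_2)}\bigr).$$
As $r\to0$, it converges smoothly to the standard torus $S^1\times S^1$, and its framing converges to a translation invariant one. The holomorphic disks covering the inner disk have $z_2$ constant, and those covering the annulus have $z_1z_2$ constant. They converge to the two families of coordinate disks. Exchanging the coordinates of $\mathbb C^2$ exchanges these families and preserves the invariant Spin structure. So the two degrees agree.

By Theorem \ref{thm:OSS}, $s$ differs from $S$ by a function $u$ on formal generators. Multiplying the chosen generator of $o(\x)$ by $u(\x)$ makes $s=S$.
\end{proof}

We make this choice from now on.

\begin{cor}\label{cor:zero}
Let $\calh$ be nice for $Q$, and let $D$ be a positive domain with $\mu(D)=1$ and $n_Q(D)=0$. For \emph{every} model $a$ of $\calh$, we have $a(D)=S(D)$ if $D$ is an empty polygon, and $a(D)=0$ otherwise.
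\end{cor}

\begin{proof}
By Lemma \ref{lem:positive}, $D$ is indecomposable, so $a(D)=c(D)$. Apply Theorem \ref{thm:SW} and Proposition \ref{prop:signs}.
\end{proof}

\subsection{Domains which cross the basepoints}

\begin{prop}\label{prop:lower}
Let $\calh$ be nice for $Q$, and let $D$ be a positive domain with $\mu(D)=1$ and $n_Q(D)\geq1$. Then there is a basepoint system $Q'$ with $n_{Q'}(D)<n_Q(D)$.
\end{prop}

\begin{proof}
Form the bipartite graph with vertices $A_1,\ldots,A_k$ and $B_1,\ldots,B_k$, and with one edge from $A_i$ to $B_j$ for each region in $A_i\cap B_j$. Give each edge the multiplicity of $D$ as its weight. Basepoint systems correspond to perfect matchings.

Suppose that $Q$ has the least weight among all perfect matchings, and put $m=n_Q(D)$. By Egerv\'ary's theorem \cite[Chapter 17]{Sch}, there are integers $s_i$ and $t_j$, with total sum $m$, such that $s_i+t_j$ is at most the weight of every edge from $A_i$ to $B_j$. Then
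$$E=D-\sum_i s_iA_i-\sum_j t_jB_j$$
is a positive domain with the same endpoints as $D$. (For $k=1$, this is just $D-m\Sigma$.) It has $n_Q(E)=0$ and $\mu(E)=1-2m<0$. This contradicts Lemma \ref{lem:positive}.
\end{proof}

\section{Algorithm to get nice Heegaard diagrams by finger moves}\label{sec:nice}

Take an arc in a region, running from a $\beta$ edge to an $\alpha$ edge. The \emph{finger move} along this arc pushes the $\beta$ edge along it and just across the $\alpha$ edge. The move is supported in a thin disk $\Delta$ around the arc. It creates two intersection points and a bigon region $T$, the \emph{tip}. Pushing the $\alpha$ edge the opposite way gives the same diagram up to an isotopy supported in $\Delta$, and we use both descriptions. A longer finger is a sequence of such moves. We always choose $\Delta$ disjoint from the existing intersection points and from the given finite set of marked points. In particular, basepoint systems among the marked points remain basepoint systems.

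Let $Q=\{q_1,\ldots,q_k\}$ be a basepoint system, with $q_j\in B_j$. We call the regions containing these points \emph{base regions}.

\subsection*{Step 1. Making every region a disk.}

This is the first step of the algorithm in \cite[Section 4.1]{SW}, and it uses only finger moves. One first makes each circle meet the other family. Then one repeatedly pushes a finger between two different boundary components of a region. Once all regions are disks, further finger moves keep them so.

\subsection*{Step 2. Making the base regions touch every $\beta$ circle on both sides.}

Cutting $\Sigma$ along $\bm\beta$ gives compact planar surfaces $\overline B_1,\ldots,\overline B_k$. We arrange that
\begin{equation}\label{eq:touch}
\text{every boundary circle of $\overline B_j$ contains an edge of the region of $q_j$.}
\end{equation}
Suppose a boundary circle $C$ of $\overline B_j$ does not. Choose a shortest chain of regions in $\overline B_j$, adjacent along $\alpha$ edges, from the region of $q_j$ to a region with an edge on $C$. Draw an arc through this chain from $q_j$ to $C$. Push the $\alpha$ arcs which cross it along the arc and through $C$, starting with the one nearest to $C$. The region of $q_j$ now reaches $C$.

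During these moves a base region can only be extended or lose a small bigon. So it still touches every circle that it touched before. After finitely many repetitions, \eqref{eq:touch} holds.

\subsection*{Step 3. Removing the other regions with more than four sides.}

We maintain \eqref{eq:touch}, together with a list $R_1,\ldots,R_t$ of distinct regions such that
\begin{itemize}
\item $R_1,\ldots,R_k$ are the base regions;
\item each $R_i$ with $i>k$ shares a $\beta$ edge with an earlier member of the list;
\item every unlisted region is a bigon or a square.
\end{itemize}
At the start we can list all the regions in this way, because each $A_i$ is connected and contains a base region. If $t=k$, the diagram is nice. If $t>k$ and $R_t$ is a bigon or a square, we remove it from the list.

Otherwise $R_t$ is a $2n$-gon with $n\geq3$. Let $b$ be a $\beta$ edge which it shares with an earlier region $R_*$. Let $a_1,\ldots,a_n$ be its $\alpha$ edges in cyclic order, starting next to $b$. Push a finger from $b$ across $R_t$ and out through $a_2$. Whenever the finger enters an unlisted square, continue through the opposite edge. Stop as soon as it enters a listed region or an unlisted bigon. The chain of squares never turns around, and each step determines the previous one. So the finger visits no square twice, does not come back through $a_2$, and eventually stops.

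\begin{lemma}
The finger does not return to $R_t$.
\end{lemma}

\begin{proof}
If it did, the core of the chain of squares would close up inside $R_t$ to a simple closed curve $\gamma$. This curve lies in some $\overline B_j$ and is disjoint from the region of $q_j$. Since $\overline B_j$ is planar, $\gamma$ separates it. The curve crosses $R_t$ between two different $\alpha$ edges, so $R_t$ has a $\beta$ edge on each side of it. Hence each of the two pieces contains a boundary circle of $\overline B_j$. A boundary circle in the piece not containing $q_j$ violates \eqref{eq:touch}.
\end{proof}

The finger extends $R_*$, and divides $R_t$ into a square and a $(2n-2)$-gon. The latter shares a $\beta$ edge with $R_*$, and we put it in the place of $R_t$. Each square along the way is divided into three squares. The region where the finger stops loses a small bigon. If that region was an unlisted bigon, what remains is a square. If it was listed, what remains keeps all its $\beta$ edges, and takes its place in the list. Thus the three conditions and \eqref{eq:touch} still hold.

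\begin{proof}[\bf Proof of Theorem \ref{thm:nice}]
Carry out Steps 1 and 2. Each operation in Step 3 either shortens the list, or keeps its length and lowers the number of sides of its last member. So we reach $t=k$ after finitely many operations.
\end{proof}

\section{Algorithm to count all holomorphic disks}\label{sec:algorithm}

\subsection{Undoing a finger move}

Let $\calh'$ be obtained from $\calh$ by one finger move, with support $\Delta$ and tip $T$. Write $\partial$ and $\partial'$ for the two differentials. Name the new intersection points $u_+$ and $u_-$, so that $T$ is a bigon from $u_+$ to $u_-$.

The generators of $\calh'$ are of three types. The \emph{old} ones are the generators of $\calh$. The others contain $u_+$ or $u_-$, and come in pairs $\y^+,\y^-$ with the same remaining coordinates. Let $1_0$, $1_+$ and $1_-$ be the sums of the trivial domains at the generators of each type. The only nontrivial domains supported on the tip are $T$, from $\y^+$ to $\y^-$, and $-T$, from $\y^-$ to $\y^+$. In particular, a domain is determined by its endpoints and its multiplicities outside $T$.

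Call a domain of $\calh'$ \emph{semipositive} if its multiplicities outside $T$ are nonnegative. Formal sums of semipositive domains form a ring $\cala^+$ containing $\cala(\calh')$. For $a\in\cala^+$, write $a_{ij}=1_i\,a\,1_j$.

Domains of $\calh$ correspond bijectively to domains of $\calh'$ between old generators, with the same multiplicities outside $\Delta$. Indeed, let $m_1$, $m_2$ and $m_3$ be the multiplicities behind the $\beta$ edge, along the arc, and beyond the $\alpha$ edge. A domain has no corner at $u_\pm$ exactly when it has the same multiplicity $m_2$ on both sides of the finger, and multiplicity $m_1+m_3-m_2$ on $T$. The correspondence preserves the Euler measure, and hence the index. So we identify
$$\cala(\calh)=1_0\,\cala^+\,1_0 .$$

\begin{lemma}\label{lem:continuation}
There is an element $\Phi\in1_0\cala^+$ of index zero with $\partial\Phi=\Phi\partial'$, in which the trivial domain at every old generator has coefficient $1$.
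\end{lemma}

\begin{proof}
Realize the move by a Hamiltonian isotopy supported in $\Delta$, giving back the area of the finger next to its base. Let $\Phi$ be the continuation map of \cite[Section 7.3]{OS1}, which counts strips of index zero with moving boundary condition.

Consider a homotopy class of such strips, from a generator $\x$ of $\calh$ to a generator $\y$ of $\calh'$. Attaching the reverse of the constant strip at $\x$ turns it into a domain of $\calh'$ from $\x$ to $\y$, with the same index and the same multiplicities outside $\Delta$. We record each strip by this domain. Every region other than $T$ meets the complement of $\Delta$, so by positivity of intersections only semipositive domains occur. The chain map relation is proved one homotopy class at a time, so it reads $\partial\Phi=\Phi\partial'$.

Now consider the trivial domain at an old generator $\x$. A piece breaking off from its moduli space would have multiplicity zero outside $\Delta$. Such a piece in $\calh$ is trivial. Such a piece in $\calh'$ is supported on $T$ and ends at an old generator, so it is trivial too. Bubbles are excluded because they have a positive multiplicity outside $\Delta$. So we may compute the count with $\Sym^N(\mathfrak j)$.

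A strip then corresponds to a holomorphic map to $\Sigma$ from a branched cover of the strip. Each component of the cover is asymptotic to a coordinate of $\x$, and these coordinates lie outside $\Delta$. By the open mapping theorem, a nonconstant component would give a positive multiplicity outside $\Delta$. So the only solution is the constant strip. It is regular and induces the identity on $o(\x)$.
\end{proof}

Let $a$ be a model of $\calh'$, and put $b=a_{+-}$. The tip is a region, so it is indecomposable, and $a(T)=S(T)=\pm1$ for each pair $\y^+,\y^-$. Write $b=b_0+b_1$, where $b_0$ consists of the terms $T$. Then $b_0$ has an inverse in $1_-\cala^+1_+$, consisting of the terms $-T$ with the same signs. Every term of $b_1$ has a positive multiplicity outside $T$. So the series
$$b^{-1}=\sum_{n\geq0}(-b_0^{-1}b_1)^n\,b_0^{-1}$$
converges in $\cala^+$. Define
\begin{equation}\label{eq:red}
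\red(a)=a_{00}-a_{0-}\,b^{-1}\,a_{+0}\ \in\ \cala(\calh).
\end{equation}

\begin{prop}\label{prop:undo}
If $a$ is a model of $\calh'$, then $\red(a)$ is a model of $\calh$.
\end{prop}

\begin{proof}
Put $\pi=1_0-b^{-1}a_{+0}\in\cala^+1_0$. It has index zero, and direct multiplication gives
$$1_0\,\pi=1_0,\qquad 1_+\,\pi=0,\qquad 1_0\,a\pi=\red(a),\qquad 1_+\,a\pi=0 .$$
So $r=a\pi-\pi\red(a)$ lies in $1_-\cala^+1_0$. Since $a^2=\omega$ commutes with $1_+$,
$$br=1_+\,ar=\omega\,1_+\pi-1_+\,a\pi\red(a)=0 .$$
Hence $r=0$, that is, $a\pi=\pi\red(a)$.

Write $a=f^{-1}\partial'f$, and put $F=\Phi f\pi\in1_0\cala^+1_0=\cala(\calh)$. Then $F$ has index zero, and $\partial F=F\red(a)$. Suppose the trivial domain at an old generator is a concatenation of semipositive domains. All of them are supported on $T$, and the first starts at an old generator, so all are trivial. Its coefficient in $F$ is therefore the product of its coefficients in $\Phi$, $f$ and $\pi$, which is $1$. So $F$ is a gauge transformation, and $\red(a)=F^{-1}\partial F$.
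\end{proof}

Written out, \eqref{eq:red} says that
\begin{equation}\label{eq:zigzag}
\red(a)(D)=\sum(-1)^{r-1}\,a(D_1)\,S(T_1)\,a(D_2)\cdots S(T_{r-1})\,a(D_r).
\end{equation}
The sum is over $r\geq1$ and over all zigzags
$$\x\xrightarrow{\ D_1\ }\y_1^-\xleftarrow{\ T_1\ }\y_1^+\xrightarrow{\ D_2\ }\cdots\xleftarrow{\ T_{r-1}\ }\y_{r-1}^+\xrightarrow{\ D_r\ }\y$$
with total domain $D$. Here each $T_i$ is the tip, and each $D_i$ is a positive domain of index one in $\calh'$, other than the tip. The sum is finite, and
\begin{equation}\label{eq:monotone}
n_p(D_i)\leq n_p(D)\quad\text{for every marked point } p\notin\Delta .
\end{equation}

\subsection{The algorithm}

Let $\calh_0$ be the given pointed diagram, and fix $M$. Choose a set $P$ with one point in each region of $\calh_0$. All diagrams below are obtained from $\calh_0$ by finger moves avoiding $P$.

In any such diagram, a domain is determined by its endpoints and its multiplicities at $P$. To see this, note that two domains with the same endpoints differ by a two-chain bounded by a sum of whole circles. Such two-chains correspond under finger moves, with the same multiplicities at $P$. In $\calh_0$, a two-chain vanishing on $P$ is zero. Consequently there are only finitely many positive domains with $n_P\leq M$, and they can be listed by solving linear equations.

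\begin{defn}
A \textbf{request} on $\calh$ is a finite set $\calf$ of pairs $(Q,j)$, where $Q$ is a basepoint system and $0\leq j\leq M$. Let $\cald(\calh,\calf)$ be the set of positive domains $D$ of index one such that $n_P(D)\leq M$ and
$$n_Q(D)\leq j\quad\text{for at least one }(Q,j)\in\calf .$$
An \textbf{answer} to the request is a function $\cald(\calh,\calf)\to\Z$ which is the restriction of some model of $\calh$.
\end{defn}

The empty request is answered by the empty function. A nonempty request $\calf$ on $\calh$ is answered by the following recursive procedure.

\subsection*{Step 1. Making the diagram nice.}

Choose a pair $(Q,j)\in\calf$. By Theorem \ref{thm:nice}, construct a diagram $\calh'$ which is nice for $Q$, using finger moves that avoid $P$ and all the points occurring in $\calf$.

\subsection*{Step 2. Answering a simpler request.}

Form a request $\calf'$ on $\calh'$ by removing $(Q,j)$ from $\calf$. If $j\geq1$, also add the pairs $(Q',j-1)$, where $Q'$ runs over the basepoint systems of $\calh'$, taking one for each possible set of regions. Call the procedure on $(\calh',\calf')$, and let $a$ be the function it returns.

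\subsection*{Step 3. Counting polygons.}

If $j=0$, extend $a$ to the domains $D$ with $n_Q(D)=0$: set $a(D)=S(D)$ for empty polygons, and $a(D)=0$ for the others. If $j\geq1$, add nothing. In either case, restrict $a$ to $\cald(\calh',\calf)$.

\subsection*{Step 4. Cancelling.}

Undo the finger moves of Step 1 in reverse order, applying \eqref{eq:zigzag} each time. Return the resulting function on $\cald(\calh,\calf)$.

\begin{prop}\label{prop:correct}
The procedure terminates and returns an answer.
\end{prop}

\begin{proof}
Let $\nu_i$ be the number of pairs in a request with second entry $i$. Passing from $\calf$ to $\calf'$ lowers $\nu_j$, and does not change $\nu_i$ for $i>j$. So $(\nu_M,\ldots,\nu_0)$ decreases in the lexicographic order, and the procedure terminates. By induction on this order, the function returned in Step 2 is the restriction of a model $\tilde a$ of $\calh'$.

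Suppose $j=0$. By Corollary \ref{cor:zero}, the values assigned in Step 3 are those of every model of $\calh'$, and in particular those of $\tilde a$. Every other domain in $\cald(\calh',\calf)$ lies in $\cald(\calh',\calf')$.

Suppose $j\geq1$, and let $D$ be a positive domain of index one with $n_Q(D)\leq j$. Then $n_{Q'}(D)\leq j-1$ for some basepoint system $Q'$. If $n_Q(D)=0$ we take $Q'=Q$, and otherwise we use Proposition \ref{prop:lower}. Hence $\cald(\calh',\calf)\subset\cald(\calh',\calf')$.

In both cases, Step 3 produces the restriction of $\tilde a$ to $\cald(\calh',\calf)$. Now consider one of the moves in Step 4. Its support avoids $P$ and the points of $\calf$. By \eqref{eq:monotone}, when $D$ belongs to the request $\calf$ before the move, all the domains $D_i$ in \eqref{eq:zigzag} belong to it after the move. So the formula uses only known values. By Proposition \ref{prop:undo}, it gives the restriction of a model.
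\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:counts}]
Choose a basepoint system $Q\subset P$, and run the procedure on $\calh_0$ with the request $\{(Q,M)\}$. Since $n_Q\leq n_P$ on positive domains, this request covers every positive domain of index one with $n_P\leq M$. The output agrees on these domains with $f^{-1}\partial f$, for a single gauge transformation $f$.
\end{proof}

\subsection{The chain complexes}

\begin{proof}[\bf Proof of Theorem \ref{thm:homology}]
By winding, we may assume that the diagram is strongly $\s$-admissible; see \cite[Section 5]{OS1}, and \cite{Zem} for several basepoints. For a generator $\x$ representing $\s$, this says that there is no nontrivial positive domain of index zero from $\x$ to itself. The condition can be checked by linear programming.

For generators $\x$ and $\y$ in $\s$, the positive domains from $\x$ to $\y$ of a given index are then the lattice points of a bounded rational polyhedron. So they are finite in number and can be listed. Choose $M$ so that all those of index one have $n_P\leq M$. Theorem \ref{thm:counts} now gives the whole part of a model $a=f^{-1}\partial f$ which belongs to $\s$.

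For a diagram with one basepoint $w$, send a domain $D$ from $\x$ to $\y$ to the $\Z[U]$-linear map which takes $\x$ to $U^{n_w(D)}\y$ and the other generators to zero. This takes concatenation to composition. By the finiteness just noted, $\partial$, $a$, $f$ and $f^{-1}$ all give well defined maps, and $\partial$ gives the differential of $CF^-(Y,\s)$. Therefore $f$ gives an isomorphism between $CF^-(Y,\s)$ and the explicit complex
$$\x\longmapsto\sum_{\y}\ \sum_{D\text{ from }\x\text{ to }\y}a(D)\,U^{n_w(D)}\,\y .$$
It preserves the relative grading, because $f$ has index zero. This is a finitely generated free complex over $\Z[U]$, and the other three versions are obtained from it by tensor product.

The argument used only that the weight $U^{n_w(D)}$ is multiplicative under concatenation. For a link with basepoints $w_i$ and $z_i$, use the weight $\prod_iU_i^{n_{w_i}(D)}V_i^{n_{z_i}(D)}$. For twisted coefficients, multiply the weight by the group element assigned to $D$ in \cite{OS2}. Any other coherent system of orientations differs from ours by a multiplicative sign on domains, which can be included in the weight as well.
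\end{proof}

\section{Examples}\label{sec:examples}

\subsection{A hexagon}

Let $R$ be an embedded hexagonal region, regarded as a domain from $\x$ to $\y$ with its corners alternately in $\x$ and $\y$. Push a finger from a $\beta$ edge through the opposite $\alpha$ edge. This divides $R$ into two squares $R_1$ and $R_2$, and the domain $R$ corresponds to $R_1-T+R_2$. With the squares suitably numbered, the only zigzag in \eqref{eq:zigzag} is
$$\x\xrightarrow{\ R_1\ }\y_1^-\xleftarrow{\ T\ }\y_1^+\xrightarrow{\ R_2\ }\y .$$
All the domains involved are indecomposable, so
$$c(R)=-S(R_1)\,S(T)\,S(R_2).$$
This recovers the familiar fact that a hexagon counts once, and gives its sign.

\subsection{The trefoil}

The standard genus one diagram of a trefoil has three generators $\x$, $\y$, $\y'$ and three regions. For one of the two trefoils, there are bigons $D_w$ from $\x$ to $\y$ and $D_z$ from $\x$ to $\y'$, containing the basepoints $w$ and $z$. The third region is an octagon, in which we choose a point $p$.

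The positive domains of index one are $D_w$, $D_z$, $\Sigma-D_w$ and $\Sigma-D_z$. The first two miss $p$, the third misses $w$, and the fourth misses $z$. So the request $\{(p,0),(w,0),(z,0)\}$, which takes three nice diagrams, determines the full knot complex. The given diagram is already nice for $p$, and shows that the two bigons count $\pm1$. Since $a^2=0$, the other two domains must come out with coefficient zero. The resulting differential is $\x\mapsto\pm U\y\pm V\y'$.

\subsection{The terms linear in $U$}

Take any diagram with one basepoint $w$, and the request $\{(w,1)\}$. The algorithm first makes the diagram nice for $w$, and marks a point $p_1,\ldots,p_m$ in each region of the result. By Proposition \ref{prop:lower}, every positive domain of index one with $n_w\leq1$ in this nice diagram misses some $p_i$. The algorithm then makes the diagram nice for $p_1,\ldots,p_m$ in turn, each diagram being obtained from the previous one. It goes back through these diagrams, counting the polygons that miss $p_i$ at the $i$-th one and cancelling tips in between. The output is $CF^-/U^2$ over $\Z$.

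\end{document}
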